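\documentclass[11pt]{amsart}

\usepackage{amsmath, amsthm, amsfonts, amssymb}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}

\newcommand{\co}{\colon\thinspace}
\newcommand{\R}{\mathbb{R}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cM}{\mathcal{M}}
\DeclareMathOperator{\Vol}{Vol}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\per}{per}
\DeclareMathOperator{\sys}{sys}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\dive}{div}

\begin{document}

\title[The generalized Geroch conjecture]{Macroscopic scalar curvature and the generalized Geroch conjecture}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove Gromov's generalized Geroch conjecture in every dimension: for any Riemannian metric on the $n$--torus and any $R > 0$, some ball of radius $R$ in the universal cover has at least the Euclidean volume. The same holds for every closed enlargeable manifold, and unless the metric is flat, some ball of radius $R$ is strictly larger than Euclidean. The proof passes from a weighted Sobolev inequality to balls of a prescribed radius by a variational argument for packings by balls of varying radii.
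\end{abstract}

\maketitle

\section{Introduction}

Our main result is the following sharp estimate, in which $\omega_n$ is the volume of the unit ball in $\R^n$.

\begin{theorem}\label{main-thm}
Let $(M, g)$ be a closed enlargeable Riemannian manifold of dimension $n \geq 2$, for instance the $n$--torus with an arbitrary metric. Then for every $R > 0$ the universal cover of $M$ contains a ball $B(x, R)$ with
\[\Vol B(x, R) \geq \omega_n R^n.\]
If $g$ is not flat, then for every $R > 0$ there is a ball for which the inequality is strict.
\end{theorem}

In the language of Guth's essay~\cite{GuthMet}, a manifold has positive macroscopic scalar curvature at scale $R$ if all balls of radius $R$ in its universal cover have less than the Euclidean volume. The generalized Geroch conjecture, which goes back to Gromov~\cite{Gromov86} and receives its name in~\cite{GuthMet}, says that no metric on the torus has positive macroscopic scalar curvature at any scale. Theorem~\ref{main-thm} proves this conjecture and determines the case of equality.

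The two limiting cases are well-known theorems. Letting $R \rightarrow 0$ shows that the torus has no metric of positive scalar curvature, as proved by Schoen and Yau for $n \leq 7$~\cite{SY79} and by Gromov and Lawson in general~\cite{GL80}. Letting $R \rightarrow \infty$ gives the inequality of Burago and Ivanov for the asymptotic volume of a torus~\cite{BI95}. For fixed $R$, Guth proved the inequality with a smaller constant in place of $\omega_n$. His paper~\cite{Guth10} does this for tori by a macroscopic stability inequality, and~\cite{Guth11} covers all closed aspherical manifolds. Papasoglu's method~\cite{Papasoglu20}, as developed by Nabutovsky~\cite{Nabutovsky22}, gives constants of the form $c^n/n!$, which fall short of $\omega_n$ by a factor of roughly $n^{n/2}$. The sharp statement for $n = 2$ appears in a recent note of Chodosh and Vikman~\cite{CV26}, whose argument depends on the uniformization theorem.

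We recall the definition of enlargeability from~\cite{GL80, GL83}, omitting the spin condition. All manifolds below are connected and have dimension $n \geq 2$. The \textbf{\textit{hyperspherical radius}} of a complete oriented Riemannian manifold $X$ is the supremum of the numbers $\varrho$ for which there is a $1$--Lipschitz map from $X$ to the round $n$--sphere of radius $\varrho$ that is constant outside a compact set and has nonzero degree. A closed manifold is \textbf{\textit{enlargeable}} if it has oriented covers of arbitrarily large (or infinite) hyperspherical radius. This property does not depend on the metric. It holds for every closed manifold that admits nonpositive sectional curvature, and for every closed oriented manifold that maps to such a manifold with nonzero degree.

The inequality in Theorem~\ref{main-thm} comes from the following estimate, which needs no group action.

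\begin{theorem}\label{radius-thm}
Let $X$ be a complete oriented Riemannian manifold of dimension $n$. Suppose that for some $R > 0$ and some $0 < \eta < 1$, every ball of radius $R$ in $X$ has volume at most $(1-\eta)\,\omega_n R^n$. Then the hyperspherical radius of $X$ is at most $500\, n^3 \eta^{-2} R$.
\end{theorem}

Theorem~\ref{main-thm} locates the exact threshold at which volumes of balls begin to restrict topology. Alpert shows in~\cite[Proposition 4]{Alpert17} that if $\Sigma$ is a closed surface and the unit balls in the universal cover of $(\Sigma \times S^1, g)$ have volume at most a small constant $V_0$, then $\Sigma$ is $S^2$ or $\R P^2$. By Theorem~\ref{main-thm} every $V_0 < \frac{4}{3}\pi$ works, and the flat torus shows that $\frac{4}{3}\pi$ does not. More generally, a closed oriented $3$--manifold with no metric of positive scalar curvature is enlargeable~\cite[Theorem 3]{KN13}. So a closed oriented $3$--manifold admits positive macroscopic scalar curvature at some scale if and only if it admits positive scalar curvature. Also, a ball in the universal cover whose radius is half the systole projects injectively, so every closed enlargeable manifold satisfies
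\[\Vol M \geq \omega_n \left(\tfrac{1}{2}\sys M\right)^n.\]
For flat tori this is Minkowski's bound on the shortest vector of a lattice. Our proof does not cover arbitrary aspherical manifolds, and it does not address Guth's companion conjecture for hyperbolic manifolds~\cite[Conjecture 2]{Guth11}.

Section~\ref{section-weight} proves Lemma~\ref{weight-lemma}, which says that a manifold of large hyperspherical radius carries a weight for which the Euclidean Sobolev inequality almost holds. Section~\ref{section-packing} contains the main step, Lemma~\ref{packing-lemma}, which turns any such weighted inequality into a statement about balls of a prescribed radius, with no loss in the constant. Theorem~\ref{radius-thm} follows from these two lemmas. Section~\ref{section-zero} treats the case of equality and finishes the proof of Theorem~\ref{main-thm}.

\section{Weight lemma and large hyperspherical radius}\label{section-weight}

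We write $n' = n/(n-1)$. Balls are open, and integrals and norms $\Vert \cdot \Vert_{n'}$ are taken with respect to Riemannian volume. A \textbf{\textit{test function}} is a nonnegative, compactly supported Lipschitz function $p$ with $\Vol\{p > 0\} \leq 2\omega_n$.

\begin{lemma}[Weight lemma]\label{weight-lemma}
Let $0 < \theta < \frac{1}{2}$, and let $X$ be a complete oriented Riemannian manifold of hyperspherical radius greater than $5n\theta^{-2}$. Then there are compact sets $K_0 \subset K$ in $X$, a $1$--Lipschitz function $u \co X \rightarrow [0, 1]$ equal to $1$ on $K_0$ and to $0$ outside $K$, and a nonnegative $w \in L^{n'}(X)$ vanishing outside $K$, such that
\[\int_{K_0} w = 1, \qquad \int_{K \setminus K_0} w \leq \theta,\]
and such that every test function $p$ vanishing outside $K$ satisfies
\[\int w \vert \nabla p\vert \geq (1-\theta)\, n\, \omega_n^{1/n}\, \Vert pw \Vert_{n'}.\]
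\end{lemma}

The proof combines two known ideas. The first is Gromov's proof of the isoperimetric inequality by mass transport~\cite[Appendix I]{MS86}, in the version that uses Brenier's map (see~\cite{CNV04}). The second is the barycenter method of Besson, Courtois, and Gallot~\cite{BCG95}, in which one defines a map by minimizing a convex function and bounds its Jacobian by differentiating the equation for the minimum.

We use the following standard results.
\begin{itemize}
\item \emph{Brenier's theorem}~\cite{Brenier91}. For each compactly supported probability measure $m$ on $\R^n$ there is a convex function on the open unit ball, unique up to an additive constant, whose gradient pushes the normalized Lebesgue measure of the ball forward to $m$.
\item \emph{Alexandrov's theorem}~\cite[Theorem 14.25]{Villani09}. If $\psi \co \R^n \rightarrow \R$ is convex, then for almost every $z$ there is a symmetric positive semidefinite matrix $H$ such that all subgradients $\xi \in \partial\psi(z + h)$ satisfy $\xi = \nabla\psi(z) + Hh + o(\vert h\vert)$.
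\item \emph{The minimax theorem}~\cite{Sion58}. Let $A$ and $B$ be convex subsets of topological vector spaces, with $A$ compact. Let $\Phi \co A \times B \rightarrow \R$ be affine in each variable, upper semicontinuous in the first, and continuous in the second. Then $\inf_B \max_A \Phi = \max_A \inf_B \Phi$.
\end{itemize}

\begin{lemma}\label{map-lemma}
Let $F \co X \rightarrow \R^n$ be $1$--Lipschitz, and let $\lambda > 0$. For finitely many indices $j$, let $p_j$ be a test function and let $\mu_j$ be a compactly supported probability density on $X$. Then there is a Lipschitz map $f \co X \rightarrow \R^n$ with $\vert f - F\vert \leq \lambda^{-1}\sum_j p_j$, such that almost everywhere on the set where $df$ is invertible we have
\[n\,\omega_n^{1/n} \sum_j p_j\, \mu_j^{1/n} \leq \sum_j \vert \nabla p_j \vert + n\lambda.\]
\end{lemma}

\begin{proof}
Given a compactly supported probability measure $m$ on $\R^n$, let $\psi_m^*$ be the function from Brenier's theorem with $\psi_m^*(0) = 0$, and let
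\[\psi_m(z) = \sup_{\vert \xi\vert < 1} \big(\langle \xi, z\rangle - \psi_m^*(\xi)\big).\]
The function $\psi_m$ is convex and $1$--Lipschitz. If $z = \nabla\psi_m^*(\xi)$, then $\xi \in \partial\psi_m(z)$. Hence every compact set $A \subset \R^n$ satisfies
\begin{equation}\label{subgradient}
\Vol \partial\psi_m(A) \geq \omega_n\, m(A).
\end{equation}
For measures supported in a fixed ball, the functions $\psi_m^*$ are uniformly Lipschitz. Uniform convergence of convex functions implies almost everywhere convergence of their gradients. So by the Arzel\`a--Ascoli theorem and the uniqueness in Brenier's theorem, weak convergence of such measures implies uniform convergence of $\psi_m^*$, and therefore of $\psi_m$.

Consider the closed convex set of continuous maps $f$ with $\vert f - F\vert \leq \lambda^{-1}\sum_j p_j$, under the uniform distance. Given such an $f$, let $m_j$ be the pushforward of $\mu_j$ under $f$, let $\psi_j = \psi_{m_j}$, and define $\widehat{f}(y)$ to be the unique minimum point of
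\[z \longmapsto \sum_j p_j(y)\,\psi_j(z) + \frac{\lambda}{2}\vert z - F(y)\vert^2.\]
There are subgradients $\xi_j(y) \in \partial\psi_j(\widehat{f}(y))$, each of length at most $1$, with
\begin{equation}\label{critical}
\sum_j p_j(y)\,\xi_j(y) + \lambda\big(\widehat{f}(y) - F(y)\big) = 0.
\end{equation}
So $\widehat{f}$ satisfies the same bound as $f$. Subtract the equations~\eqref{critical} at two points $y$ and $y'$, and take the inner product with $\widehat{f}(y) - \widehat{f}(y')$. Monotonicity of subgradients gives
\[\lambda \vert \widehat{f}(y) - \widehat{f}(y')\vert \leq \sum_j \vert p_j(y) - p_j(y')\vert + \lambda \vert F(y) - F(y')\vert.\]
Thus the maps $\widehat{f}$ are uniformly Lipschitz, and they equal $F$ outside a fixed compact set. The function being minimized is uniformly convex, so $\widehat{f}$ depends continuously on $f$. By Schauder's fixed point theorem we may choose $f$ with $\widehat{f} = f$.

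Let $Y$ be the set where $df$ exists and is invertible. By the area formula, the preimage in $Y$ of a null set is null. So for almost every $y \in Y$, each $\psi_j$ has a Hessian $H_j$ at $z = f(y)$ in the sense of Alexandrov's theorem, the functions $F$ and $p_j$ are differentiable at $y$, and $y$ is a Lebesgue point of each $\mu_j$. Fix such a point, and let $A$ be the closed ball of radius $t$ around $z$. As $t \rightarrow 0$, the preimage of $A$ contains an ellipsoid around $y$ of volume $(\vert \det df\vert^{-1} - o(1))\Vol A$, so
\[m_j(A) \geq \big(\mu_j(y)\, \vert\det df\vert^{-1} - o(1)\big)\Vol A.\]
On the other hand $\Vol \partial\psi_j(A) \leq (\det H_j + o(1))\Vol A$. By~\eqref{subgradient} we get
\begin{equation}\label{monge}
\det H_j \cdot \vert \det df\vert \geq \omega_n\, \mu_j(y).
\end{equation}

Differentiating~\eqref{critical} at $y$ gives
\[\Big(\sum_j p_j H_j + \lambda I\Big)\, df = -\sum_j \xi_j \otimes dp_j + \lambda\, dF.\]
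Call this linear map $L$. The sum of the singular values is a norm, so for $L$ it is at most $\sum_j \vert\nabla p_j\vert + n\lambda$. It is also at least $n\vert\det L\vert^{1/n}$. By Minkowski's determinant inequality and~\eqref{monge},
\[\vert\det L\vert^{1/n} \geq \sum_j p_j \big(\det H_j \cdot \vert\det df\vert\big)^{1/n} \geq \omega_n^{1/n}\sum_j p_j\,\mu_j^{1/n}. \qedhere\]
\end{proof}

\begin{proof}[Proof of Lemma~\ref{weight-lemma}]
Take a $1$--Lipschitz map of nonzero degree from $X$ to a sphere of radius $\varrho > 5n\theta^{-2}$, sending the complement of a compact set to the south pole. Let $F \co X \rightarrow \R^n$ be its composition with the projection to the equatorial plane, and let $U$ be the preimage of the open northern hemisphere. Then $U$ has compact closure, $\vert F\vert = \varrho$ on $\partial U$, and $F\vert_U$ has nonzero degree over the ball of radius $\varrho$. We set
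\[K_0 = U \cap \{\vert F\vert \leq \varrho - 2\}, \qquad K = U \cap \{\vert F\vert \leq \varrho - 1\},\]
and let $u$ be $\min(1, \varrho - 1 - \vert F\vert)$ on $K$ and $0$ elsewhere. Put $c = (1-\theta)\,n\,\omega_n^{1/n}$, and let $\mathcal{W}$ be the convex set of bounded nonnegative measurable functions $w$ on $U$ with $\int_{K_0} w = 1$ and $\int_{U \setminus K_0} w \leq \theta$.

We claim that for any $\gamma > 0$ and any finite collection of test functions $p_j$ with compact support in $U$, some $w \in \mathcal{W}$ satisfies
\begin{equation}\label{finite}
c\,\Vert p_j w\Vert_{n'} \leq \int w\vert\nabla p_j\vert + \gamma \qquad \text{for all } j.
\end{equation}
Suppose not. Consider the functions
\[G = \sum_j \nu_j \big(c\, p_j \varphi_j - \vert\nabla p_j\vert\big),\]
where $(\nu_j)$ is a probability vector and each $\varphi_j \geq 0$ has $\Vert\varphi_j\Vert_n \leq 1$. They form the convex hull of finitely many weakly compact convex subsets of $L^n(U)$, and so a weakly compact set. By assumption, for each $w \in \mathcal{W}$ one of them has $\int wG \geq \gamma$. By the minimax theorem, a single $G$ has this property for all $w \in \mathcal{W}$. Let $G_0$ be the essential infimum of $G$ on $K_0$. By concentrating $w$ where $G$ is smallest, we see that $G_0 \geq \gamma$ and that $G \geq -G_0/\theta$ almost everywhere on $U \setminus K_0$. Replace each $p_j$ by $\nu_j p_j/G_0$ and discard those that are zero. Then almost everywhere
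\begin{equation}\label{dual}
\sum_j \big(c\, p_j\varphi_j - \vert\nabla p_j\vert\big) \geq
\begin{cases} 1 & \text{on } K_0,\\ -1/\theta & \text{on } U \setminus K_0. \end{cases}
\end{equation}

On the set $\{p_j > 0\}$, the function $(1-\theta)\varphi_j + \theta(2\omega_n)^{-1/n}$ has $L^n$ norm at most $1$. So there is a probability density $\mu_j$ on this set such that $\mu_j^{1/n}$ is at least this function. We apply Lemma~\ref{map-lemma} with $\lambda = \frac{1}{2n}$. Since $n2^{-1/n} \geq 1$, almost every point where $df$ is invertible satisfies
\[\sum_j \big(c\, p_j\varphi_j - \vert\nabla p_j\vert\big) + \theta\sum_j p_j \leq \frac{1}{2}.\]
By~\eqref{dual}, almost every such point of $U$ lies outside $K_0$ and has $\sum_j p_j \leq 2\theta^{-2}$. At such a point,
\[\vert f\vert \geq \vert F\vert - 4n\theta^{-2} > \varrho - 2 - 4n\theta^{-2} > 1.\]
By the area formula, $f(U)$ meets the unit ball in a null set. But $f = F$ near $\partial U$, so $f\vert_U$ has nonzero degree over the unit ball and must cover it. This contradiction proves the claim.

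Now fix finitely many test functions with compact support in $U$, such that at each point of $K$ one of them equals $1$. If we include these in the collection and take $\gamma \leq 1$, then~\eqref{finite} bounds the norm of $w$ in $L^{n'}(K)$ independently of the rest of the collection. So the restrictions to $K$ of the resulting weights lie in a fixed weakly compact subset of $L^{n'}(K)$. Nonnegativity and the two conditions on the integral of $w$ are weakly closed, and so is the condition~\eqref{finite} for each $\gamma > 0$ and each test function vanishing outside $K$. Any finitely many of these conditions can be met at once, so some $w$ meets them all.
\end{proof}

\section{Packing lemma and positive curvature}\label{section-packing}

If the weight $w$ were constant, we could integrate the isoperimetric inequality along concentric balls and be done. But we have no pointwise control of $w$, and the hypothesis of Theorem~\ref{radius-thm} concerns only one radius, so it allows the smaller balls to be much larger than Euclidean.

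Instead we view the hypothesis as a statement about packings. Suppose that at each point $y$ we place a ball of radius $\sqrt{s(y)}$, with density $\varphi(y)^n$. The total multiplicity at a point $x$ is the integral of $\varphi^n$ over the set $\{y : d(x,y)^2 < s(y)\}$. If all unit balls are smaller than Euclidean, then we can take $s = 1$ and $\varphi > 1$ while keeping the multiplicity below $\omega_n$. The next lemma rules out such a packing.

\begin{lemma}[Packing lemma]\label{packing-lemma}
Let $K$ be a compact subset of a complete Riemannian manifold $X$, let $w \in L^{n'}(X)$ be nonnegative and vanish outside $K$, and let $\sigma > 0$. Suppose that
\begin{equation}\label{sobolev}
\int w\vert\nabla p\vert \geq n\sigma\,\Vert pw\Vert_{n'}
\end{equation}
for every nonnegative Lipschitz function $p$ such that $\{p > 0\}$ is contained both in $K$ and in some unit ball. Let $s \co X \rightarrow [0,1]$ be Lipschitz and vanish outside $K$, let $\varphi$ be positive and continuous on $K$, and suppose that for some $v < \sigma^n$ we have
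\[\int_{\{y \,:\, d(x,y)^2 < s(y)\}} \varphi^n \leq v \qquad \text{for all } x \in X.\]
Then
\[\cE(s, \varphi) := \int_K w\left(\varphi\Big(s - \frac{\vert\nabla s\vert^2}{4n}\Big) - \frac{1}{\varphi}\right) \leq 0.\]
\end{lemma}

The idea is to maximize $\cE$ over all such packings and then find a variation that increases it. Shrinking the balls frees up multiplicity along the boundaries of the sets $\{d(x, \cdot)^2 < s\}$, and we spend that on increasing $\varphi$. The functional is designed so that, by the identity~\eqref{square} below, the gain is at least the weighted perimeter of these sets. By~\eqref{sobolev} the gain exceeds the loss. A maximizer need not exist, so we use almost-maximizers, much as the stability inequalities of~\cite{Guth10, Alpert17} use almost-minimizing hypersurfaces. We also keep the radii above a small number $r$, which tends to $0$ at the end.

\begin{proof}[Proof of Lemma~\ref{packing-lemma}]
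Suppose that $(s_0, \varphi_0)$ satisfies the hypotheses and has $\cE_0 = \cE(s_0, \varphi_0) > 0$. Fix $v_1 \in (v, \sigma^n)$, and then fix $\delta \in (0, \frac{1}{2})$ with
\begin{equation}\label{delta}
\sqrt{1-\delta}\;\sigma\, v_1^{-1/n} \geq 1 + 2\delta.
\end{equation}
Let $r > 0$ be small. Constants called $C$ or $C_1$ may depend on everything fixed so far, but not on $r$. Constants called $C_r$, and those implicit in $O_r(\cdot)$, may also depend on $r$. None of them depends on the pair $(s, \varphi)$ being varied below. We write $E = s - \vert\nabla s\vert^2/4n$.

\smallskip
\emph{Step 1: A smooth constraint.} Choose a smooth nondecreasing function $k \co \R \rightarrow [0,1]$, equal to $0$ on $(-\infty, 0]$ and to $1$ on $[r^2/2, \infty)$, such that
\begin{equation}\label{cutoff}
(1 + 2\delta)\,k^{1 + 1/n} + \frac{\delta r^2}{4n}\,k' \geq (1 + \delta)\,k.
\end{equation}
To get one, take a smooth step function $k_0$ that rises from $0$ to $1$ on $[0,1]$, with $k_0' > 0$ on $(0,1)$ and $k_0'/k_0 \rightarrow \infty$ at $0$. Set $k(t) = k_0(t/\varepsilon)$ with $\varepsilon$ small. The first term of~\eqref{cutoff} is enough where $k$ is close to $1$, and the second term is enough elsewhere.

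Let $x_1, \ldots, x_J$ be a maximal $\frac{r}{4}$--separated subset of the closed $1$--neighborhood of $K$, and let $d_i = d(x_i, \cdot)$. By compactness, balls of radius $t \leq 1$ centered in this neighborhood have volume between $C^{-1}t^n$ and $Ct^n$. So $J \leq Cr^{-n}$, and for $y \in K$ and $r \leq t \leq 1$, at least $C^{-1}(t/r)^n$ of the points $x_i$ are within distance $t/2$ of $y$. Choose $q \geq 2$ so large that
\[J^{1/q} \leq \frac{2v_1}{v + v_1} \leq 2.\]
Given a Lipschitz function $s$ on $X$ and a positive measurable function $\varphi$ on $K$, we set
\[z_i = s - d_i^2, \qquad p_i = k(z_i), \qquad m_i = \int_K \varphi^n p_i, \qquad \cM(s, \varphi) = \Big(\sum_i m_i^q\Big)^{1/q}.\]
We call the pair $(s, \varphi)$ \textbf{\textit{admissible}} if $r^2 \leq s \leq \max(s_0, r^2)$ and $\cM(s, \varphi) \leq v_1$. In particular, an admissible pair has $m_i \leq v_1$ for every $i$.

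The pair $(\max(s_0, r^2), \varphi_0)$ has $m_i \leq v + Cr^n$, so it is admissible when $r$ is small. It has $\cE \geq \cE_0$, because taking the maximum with a constant increases the function and does not increase its gradient.

\smallskip
\emph{Step 2: Almost-maximizers.} Let $(s, \varphi)$ be admissible. Wherever $d_i \leq \frac{1}{2}\sqrt{s}$ we have $p_i = 1$. Thus $s^{n/2} \leq Cr^n\sum_i p_i$ on $K$, and
\begin{equation}\label{mass-bound}
\int_K \varphi^n s^{n/2} \leq Cr^n J v_1 \leq C.
\end{equation}
By H\"older's inequality and $s \leq \sqrt{s}$ we get $\int w\varphi s \leq C$. So $\cE$ is well defined in $[-\infty, \infty)$ and is bounded above on admissible pairs. If $\cE(s, \varphi) \geq 0$, then we also get
\begin{equation}\label{energy-bound}
\int w\left(\varphi s + \varphi\frac{\vert\nabla s\vert^2}{4n} + \frac{1}{\varphi}\right) \leq C_1, \qquad \int_K \varphi^n + \int w\varphi \leq C_r,
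\end{equation}
where the second bound uses $s \geq r^2$.

From now on $(s, \varphi)$ runs through a sequence of admissible pairs with $\cE \geq \cE_0$, along which $\cE$ tends to its supremum. All upper and lower limits are taken along this sequence, with $r$ fixed. Multiplying $\varphi$ by a constant greater than $1$ increases $\cE$ when $\cE$ is positive, so we may assume that $\cM(s, \varphi) = v_1$. Let
\[a_i = \frac{\partial\cM}{\partial m_i} = \Big(\frac{m_i}{v_1}\Big)^{q-1}, \qquad N = \sum_i a_i\, p_i, \qquad T = \sum_i a_i\, k'(z_i).\]
By H\"older's inequality $\sum_i a_i \leq J^{1/q} \leq 2$, so $0 \leq N \leq 2$ and $0 \leq T \leq C_r$.

We use variations of the form
\[s_t = s - t\alpha, \qquad \varphi_t = \varphi\, e^{t\beta}, \qquad 0 \leq t \leq r^2/2.\]
Here $\beta$ is measurable with $\vert\beta\vert \leq C_r$, and $\alpha$ is a Lipschitz function that vanishes where $s \leq 2r^2$ and satisfies $0 \leq \alpha \leq 2$ and $\vert\nabla\alpha\vert \leq C_r(1 + \vert\nabla s\vert)$. Both may depend on the pair. We have $r^2 \leq s_t \leq s$. By Taylor's theorem and~\eqref{energy-bound},
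\[\cE(s_t, \varphi_t) = \cE(s, \varphi) + t\,\dot\cE + O_r(t^2), \qquad \cM(s_t, \varphi_t) = v_1 + t\,\dot\cM + O_r(t^2),\]
where
\begin{align*}
\dot\cE &= \int w\left(\beta\Big(\varphi E + \frac{1}{\varphi}\Big) - \varphi\alpha + \frac{\varphi}{2n}\langle\nabla s, \nabla\alpha\rangle\right),\\
\dot\cM &= \int_K \varphi^n\,(n\beta N - \alpha T).
\end{align*}
Multiplying $\varphi_t$ by the constant $(v_1/\cM(s_t, \varphi_t))^{1/n}$ gives an admissible pair, on which $\cE$ takes the value
\[\cE(s, \varphi) + t\left(\dot\cE - \frac{\dot\cM}{nv_1}\int w\Big(\varphi E + \frac{1}{\varphi}\Big)\right) + O_r(t^2).\]
This value is at most the supremum. Passing to the limit along the sequence, and then letting $t \rightarrow 0$, we obtain
\begin{equation}\label{stationary}
\limsup\left(\dot\cE - \frac{C_1}{nv_1}\vert\dot\cM\vert\right) \leq 0.
\end{equation}

\smallskip
\emph{Step 3: Shrinking the balls.} Let $\chi = \chi(s)$ be a smooth nondecreasing function of $s$, equal to $0$ for $s \leq 2r^2$ and to $1$ for $s \geq 4r^2$. We take
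\[\alpha = \chi N, \qquad \beta = \chi T/n,\]
so that $\dot\cM = 0$. We have $\nabla N = \sum_i a_i k'(z_i)\nabla z_i$, and the term of $\dot\cE$ that contains $\chi'$ is nonnegative. Therefore $n\dot\cE \geq \sum_i a_i I_i$, where
\[I_i = \int w\chi\left[k'(z_i)\left(\varphi\Big(E + \frac{1}{2}\langle\nabla s, \nabla z_i\rangle\Big) + \frac{1}{\varphi}\right) - n\varphi p_i\right].\]
Since $\vert\nabla d_i\vert = 1$ almost everywhere, we have $\vert\nabla s - \nabla z_i\vert^2 = 4d_i^2 = 4(s - z_i)$. Expanding the square gives
\begin{equation}\label{square}
E + \frac{1}{2}\langle\nabla s, \nabla z_i\rangle = \frac{1}{4}\vert\nabla z_i\vert^2 + \frac{n-1}{4n}\vert\nabla s\vert^2 + z_i.
\end{equation}
Where $k'(z_i) > 0$ we have $0 < z_i < r^2/2$, and hence $\vert\nabla z_i\vert^2 + \vert\nabla s\vert^2 \geq 2(s - z_i) \geq r^2$. Since $\delta < \frac{n-1}{n}$, the right-hand side of~\eqref{square} is at least $\frac{1}{4}(1-\delta)\vert\nabla z_i\vert^2 + \frac{1}{4}\delta r^2$ there. We also have
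\[\frac{(1-\delta)\varphi}{4}\vert\nabla z_i\vert^2 + \frac{1}{\varphi} \geq \sqrt{1-\delta}\,\vert\nabla z_i\vert.\]
Combining these inequalities gives
\begin{equation}\label{perimeter}
I_i \geq \int w\chi\left[\sqrt{1-\delta}\,\vert\nabla p_i\vert + \frac{\delta r^2}{4}\varphi\, k'(z_i) - n\varphi p_i\right].
\end{equation}

The factor $\chi$ matters only near $x_i$. Indeed, a point with $z_i > 0$ and $d_i \geq 2r$ has $s > 4r^2$, so it lies in $K$ and has $\chi = 1$. Let $B_i = B(x_i, 3r)$, and let $e(r)$ be the largest of the norms of $w$ in $L^{n'}(B_i)$. Then $e(r) \rightarrow 0$ as $r \rightarrow 0$, and by H\"older's inequality
\begin{equation}\label{small}
\frac{1}{r}\int_{B_i} w \leq Ce(r), \qquad \int_{B_i} w\varphi p_i \leq v_1^{1/n}e(r).
\end{equation}
Let $\zeta_i = \min(1, \max(0, d_i/r - 2))$. The set $\{\zeta_i p_i > 0\}$ is contained in $K \cap B(x_i, 1)$, and
\[\vert\nabla(\zeta_i p_i)\vert \leq \chi\vert\nabla p_i\vert + r^{-1}\mathbf{1}_{B_i}.\]
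We apply~\eqref{sobolev} to $\zeta_i p_i$, and then use H\"older's inequality with $m_i \leq v_1$, to get
\[\int w\chi\vert\nabla p_i\vert \geq n\sigma\Vert p_i w\Vert_{n'} - Ce(r) \geq n\sigma v_1^{-1/n}\int w\varphi\, p_i^{1 + 1/n} - Ce(r).\]
By~\eqref{delta} and~\eqref{perimeter},
\[I_i \geq n\int w\varphi\left[(1 + 2\delta)\,p_i^{1 + 1/n} + \chi\frac{\delta r^2}{4n}k'(z_i) - \chi p_i\right] - Ce(r).\]
Outside $B_i$ the bracket is at least $\delta p_i$, by~\eqref{cutoff}. Inside $B_i$ it is at least $\delta p_i - 2p_i$. So~\eqref{small} gives $I_i \geq n\delta\int w\varphi p_i - Ce(r)$. Summing with the coefficients $a_i$ and applying~\eqref{stationary}, we conclude that
\begin{equation}\label{upper}
\limsup \int w\varphi N \leq Ce(r).
\end{equation}

\smallskip
\emph{Step 4: Increasing the density.} Divide the set $K \cap \{E > 0\}$ into the part $Z$ where $2C_1\varphi^n N \leq v_1 w\varphi E$ and the remaining part $Y$. Taking $\alpha = 0$ and $\beta = \mathbf{1}_Z$, we have
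\[\dot\cE - \frac{C_1}{nv_1}\vert\dot\cM\vert \geq \int_Z \Big(w\varphi E - \frac{C_1}{v_1}\varphi^n N\Big) \geq \frac{1}{2}\int_Z w\varphi E.\]
By~\eqref{stationary} the last integral tends to $0$. Since $\cE(s, \varphi) \geq \cE_0$, it follows that
\begin{equation}\label{lower}
\liminf \int_Y w\varphi E \geq \cE_0.
\end{equation}
On $Y$ we can write
\[w\varphi E = \big(w^2 E\,\varphi^{2-n}\big)^{\frac{1}{n}}\,\big(\varphi^n E^{n/2}\big)^{\frac{2(n-1)}{n^2}}\,\big(w^{n'}\big)^{\frac{(n-1)(n-2)}{n^2}},\]
and the three exponents add up to $1$. (For $n = 2$ the last factor is omitted.) The definition of $Y$ gives $w^2 E\varphi^{2-n} \leq Cw\varphi N$, and the integral of $\varphi^n E^{n/2}$ over $Y$ is bounded by~\eqref{mass-bound}. So H\"older's inequality gives
\[\int_Y w\varphi E \leq C\left(\int w\varphi N\right)^{1/n}.\]
Together with~\eqref{upper} and~\eqref{lower}, this shows that $\cE_0 \leq Ce(r)^{1/n}$. For small $r$ we have a contradiction.
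\end{proof}

\begin{proof}[Proof of Theorem~\ref{radius-thm}]
Rescale so that $R = 1$, and let $\theta = \eta/(10n)$, so that $\theta < \frac{1}{20}$. Suppose that the hyperspherical radius is greater than $500\,n^3\eta^{-2} = 5n\theta^{-2}$, and take $K_0$, $K$, $u$, and $w$ from Lemma~\ref{weight-lemma}. Unit balls have volume less than $\omega_n$, so the hypothesis~\eqref{sobolev} holds with $\sigma = (1-\theta)\,\omega_n^{1/n}$.

We apply Lemma~\ref{packing-lemma} with $s = u$, with the constant function
\[\varphi = (1 - 2\theta)(1-\eta)^{-1/n} \geq (1 - 2\theta)(1 + 10\theta) \geq 1 + 7\theta,\]
and with $v = (1-2\theta)^n\omega_n$. Almost everywhere on $K_0$ we have $u = 1$ and $\nabla u = 0$. Therefore
\[0 \geq \cE(u, \varphi) \geq \Big(\varphi - \frac{1}{\varphi}\Big) - \theta\Big(\varphi + \frac{1}{\varphi}\Big) \geq (1-\theta)(1 + 7\theta) - (1 + \theta) > 0,\]
which is a contradiction.
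\end{proof}

\section{Zero curvature}\label{section-zero}

In the next two lemmas, $M$ is closed and enlargeable, and every unit ball in its universal cover $\widetilde{M}$ has volume at most $\omega_n$. We identify functions on a manifold with their lifts to its covers. The first lemma produces a weight on $M$ for which the inequalities above hold without error terms, and the second shows that this weight is constant.

\begin{lemma}\label{periodic-lemma}
There is a nonnegative $w \in L^{n'}(M)$ with $\int_M w = 1$ and with the following properties.
\begin{enumerate}
\item[(a)] Every test function $p$ on $\widetilde{M}$ satisfies $\int w\vert\nabla p\vert \geq n\,\omega_n^{1/n}\Vert pw\Vert_{n'}$.
\item[(b)] Let $s \co M \rightarrow (0,1]$ be smooth and let $\varphi \co M \rightarrow (0, \infty)$ be continuous. If for all $x \in \widetilde{M}$ the integral of $\varphi^n$ over $\{y \in \widetilde{M} : d(x,y)^2 < s(y)\}$ is at most $\omega_n$, then
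\[\int_M w\left(\varphi\Big(s - \frac{\vert\nabla s\vert^2}{4n}\Big) - \frac{1}{\varphi}\right) \leq 0.\]
\end{enumerate}
\end{lemma}

\begin{proof}
For each small $\theta$, choose a cover $X = H\backslash\widetilde{M}$ to which Lemma~\ref{weight-lemma} applies, and call the resulting weight $w_\theta$. Let $W_\theta$ and $Z_\theta$ be the functions on $M$ obtained by summing $uw_\theta$ and $\mathbf{1}_{K \setminus K_0}w_\theta$ over the fibers of $X \rightarrow M$. Then $1 \leq \int_M W_\theta \leq 1 + \theta$ and $\int_M Z_\theta \leq \theta$.

Given a test function $p$ on $\widetilde{M}$, let $\widehat{p}$ be its sum over the fibers of $\widetilde{M} \rightarrow X$. We apply Lemma~\ref{weight-lemma} to the test function $u\widehat{p}$. The gradient of a sum is at most the sum of the gradients, and the power $n'$ of a sum is at least the sum of the powers, so
\[\int_{\widetilde{M}} \big(uw_\theta\vert\nabla p\vert + \mathbf{1}_{K \setminus K_0}w_\theta\, p\big) \geq (1-\theta)\,n\,\omega_n^{1/n}\Vert p\,uw_\theta\Vert_{L^{n'}(\widetilde{M})}.\]
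This holds for all test functions, so it remains true if the weights are composed with a deck transformation $\gamma$. Summing over the cosets $H\gamma$ and using the triangle inequality gives
\[\int_{\widetilde{M}} \big(W_\theta\vert\nabla p\vert + Z_\theta\, p\big) \geq (1-\theta)\,n\,\omega_n^{1/n}\Vert pW_\theta\Vert_{L^{n'}(\widetilde{M})}.\]
Applying this to finitely many test functions whose sum is at least $1$ on a fundamental domain, we see that $W_\theta$ is bounded in $L^{n'}(M)$. Let $w$ be a weak limit along a sequence $\theta \rightarrow 0$. Then $\int_M w = 1$ and (a) holds.

For (b), we apply Lemma~\ref{packing-lemma} on $X$ to the weight $w_\theta$ and the pair $(us, (1-2\theta)\varphi)$, with $\sigma = (1-\theta)\,\omega_n^{1/n}$. We may take $v = (1-2\theta)^n\omega_n$, because each set $\{d(x, \cdot)^2 < us\}$ in $X$ is contained in the image of a set $\{d(\widetilde{x}, \cdot)^2 < s\}$ in $\widetilde{M}$. The region $K \setminus K_0$ contributes $O(\theta)$ to the resulting inequality. So the integral in (b), with $W_\theta$ in place of $w$, is at most $O(\theta)$, and we can pass to the limit.
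\end{proof}

The next proof uses three standard facts about sets of finite perimeter~\cite[Chapter 3]{AFP00}, with perimeter weighted by a positive continuous function. The weighted perimeter is lower semicontinuous under $L^1$ convergence, it satisfies the coarea formula, and it is the limit of the weighted integrals of $\vert\nabla p\vert$ for suitable smooth approximations $p$ of the indicator function.

\begin{lemma}\label{constant-lemma}
The weight $w$ in Lemma~\ref{periodic-lemma} is constant.
\end{lemma}

\begin{proof}
For $x \in \widetilde{M}$, let $\vol_x$ and $\per_x$ be the pushforwards to $M$ of the volume measure and the perimeter measure of $B(x, 1)$. They depend only on the image of $x$ in $M$. By volume comparison, $B(x,1) \setminus B(x, 1-\tau)$ has volume $O(\tau)$ uniformly in $x$, so the measures $\per_x$ have uniformly bounded mass. If $h$ and $b > 0$ are continuous on $M$, then $\vol_x(h)$ is continuous in $x$ and $\per_x(b)$ is lower semicontinuous in $x$.

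We claim that for smooth $b > 0$ and continuous $h$,
\begin{equation}\label{first-order}
\text{if } \vol_x(h) < \per_x(b) \text{ for all } x, \text{ then } \int_M wh \leq n\int_M wb.
\end{equation}
Let $\Omega_{x,t} = \{y : d(x,y) < 1 - t\,b(y)\}$. By lower semicontinuity and the compactness of $M$, there is some $\gamma > 0$ such that for all $x$ and all small $t \geq 0$, the $b$--weighted perimeter of $\Omega_{x,t}$ is at least $\vol_x(h) + \gamma$. These sets are the superlevel sets of $\ell = (1 - d(x, \cdot))/b$. On the shell $B(x,1) \setminus \Omega_{x,\tau}$, which has volume $O(\tau)$, we have $b\vert\nabla \ell\vert \leq 1 + O(\tau)$. By the coarea formula, the shell has volume at least $\tau(\vol_x(h) + \gamma) - O(\tau^2)$. Hence for small $\tau > 0$ and all $x$,
\[\int_{\Omega_{x,\tau}} (1 + \tau h) \leq \Vol B(x,1) - \tau\gamma + O(\tau^2) \leq \omega_n.\]
So Lemma~\ref{periodic-lemma}(b) applies to $s = (1 - \tau b)^2$ and $\varphi = (1 + \tau h)^{1/n}$. It gives $2\tau\int_M w\,(h/n - b) \leq O(\tau^2)$, which proves~\eqref{first-order}.

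Consider the convex set of pairs $(b, h)$ with $\int wh > n\int wb$. By~\eqref{first-order}, each of them has $\vol_x(h) \geq \per_x(b)$ for some $x$. By the minimax theorem there is a probability measure $a$ on $M$ such that the averaged measures $\vol = \int\vol_x\,da(x)$ and $\per = \int\per_x\,da(x)$ satisfy $\vol(h) \geq \per(b)$ for all these pairs. Taking $b$ to be a small constant shows that $\vol(h) \geq 0$ whenever $\int wh > 0$. So the measure $\vol$ has density $\kappa w$ for some constant $\kappa > 0$. Taking $h$ to be a constant slightly larger than $n\int wb$ then shows that
\begin{equation}\label{measures}
\per \leq n \vol.
\end{equation}
For every smooth vector field $\xi$ on $M$, the divergence theorem on the balls $B(x,1)$ gives
\[\kappa\int_M w \dive\xi = \vol(\dive\xi) \leq \per(\vert\xi\vert) \leq n\kappa\int_M w\vert\xi\vert.\]
Thus $w \in W^{1,1}(M)$ and $\vert\nabla w\vert \leq nw$. It follows that $\log(w + \varepsilon)$ is $n$--Lipschitz for every $\varepsilon > 0$, so $w$ is positive and Lipschitz.

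We can now apply Lemma~\ref{periodic-lemma}(a) to smooth approximations of the indicator function of $B(x,1)$, to get
\[\per_x(w) \geq n\,\omega_n^{1/n}\Vert w\Vert_{L^{n'}(B(x,1))} \geq n\vol_x(w).\]
The second step uses H\"older's inequality and $\Vol B(x,1) \leq \omega_n$, and it is strict unless $w$ is constant on $B(x,1)$. Comparing with~\eqref{measures}, we see that $w$ is constant on $B(x,1)$ for $a$--almost every $x$. Therefore $\kappa\int_M w\vert\nabla w\vert = \vol(\vert\nabla w\vert) = 0$, and $w$ is constant.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main-thm}]
Rescale so that $R = 1$. The volume of $B(x,1)$ in $\widetilde{M}$ is a continuous function on $M$, so it attains a maximum. This maximum also bounds the volumes of unit balls in every cover of $M$. If it were less than $\omega_n$, then Theorem~\ref{radius-thm} would give a uniform bound on the hyperspherical radii of the oriented covers, and $M$ would not be enlargeable. This proves the first statement.

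For the second statement, suppose that the maximum equals $\omega_n$; we show that $g$ is flat. By Lemmas~\ref{periodic-lemma} and~\ref{constant-lemma}, every test function on $\widetilde{M}$ satisfies the Euclidean Sobolev inequality
\begin{equation}\label{euclidean}
\int\vert\nabla p\vert \geq n\,\omega_n^{1/n}\Vert p\Vert_{n'}.
\end{equation}
Fix $x \in \widetilde{M}$ and let $V(t) = \Vol B(x,t)$. Applying~\eqref{euclidean} to radial cutoff functions gives $V' \geq n\,\omega_n^{1/n}V^{1/n'}$ for almost every $t \in (0,1)$. Since $V$ is increasing, it follows that $V(t)^{1/n} - \omega_n^{1/n}t$ is nondecreasing. This function is zero at $t = 0$ and is at most zero at $t = 1$. So $V(t) = \omega_n t^n$ for all $t \leq 1$.

By~\eqref{euclidean}, smooth bounded domains of volume less than $2\omega_n$ satisfy the Euclidean isoperimetric inequality, and we have just seen that small geodesic balls attain equality. By the first variation formula, every small geodesic sphere of radius $t$ has constant mean curvature $(n-1)/t$. In the direction of a unit vector $\xi$, this mean curvature has the expansion
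\[\frac{n-1}{t} - \frac{t}{3}\Ric(\xi, \xi) + O(t^2).\]
So the Ricci curvature vanishes. Every unit ball has the Euclidean volume, so by the equality case of Bishop's volume comparison theorem, $g$ is flat.
\end{proof}

\begin{thebibliography}{Gut10b}

\bibitem[AFP00]{AFP00}
L.~Ambrosio, N.~Fusco, and D.~Pallara, \emph{Functions of bounded variation and free discontinuity problems}, Oxford University Press, 2000.

\bibitem[Alp17]{Alpert17}
H.~Alpert, \emph{Macroscopic stability and simplicial norms of hypersurfaces}, arXiv preprint, December 2017.

\bibitem[BCG95]{BCG95}
G.~Besson, G.~Courtois, and S.~Gallot, \emph{Entropies et rigidit\'es des espaces localement sym\'etriques de courbure strictement n\'egative}, Geom. Funct. Anal. \textbf{5} (1995), 731--799.

\bibitem[BI95]{BI95}
D.~Burago and S.~Ivanov, \emph{On asymptotic volume of tori}, Geom. Funct. Anal. \textbf{5} (1995), 800--808.

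\bibitem[Bre91]{Brenier91}
Y.~Brenier, \emph{Polar factorization and monotone rearrangement of vector-valued functions}, Comm. Pure Appl. Math. \textbf{44} (1991), 375--417.

\bibitem[CNV04]{CNV04}
D.~Cordero-Erausquin, B.~Nazaret, and C.~Villani, \emph{A mass-transportation approach to sharp Sobolev and Gagliardo--Nirenberg inequalities}, Adv. Math. \textbf{182} (2004), 307--332.

\bibitem[CV26]{CV26}
O.~Chodosh and N.~Vikman, \emph{Macroscopic scalar curvature bounds on surfaces}, arXiv:2609.00186, 2026.

\bibitem[GL80]{GL80}
M.~Gromov and H.~B. Lawson, Jr., \emph{Spin and scalar curvature in the presence of a fundamental group. I}, Ann. of Math. (2) \textbf{111} (1980), 209--230.

\bibitem[GL83]{GL83}
M.~Gromov and H.~B. Lawson, Jr., \emph{Positive scalar curvature and the Dirac operator on complete Riemannian manifolds}, Inst. Hautes \'Etudes Sci. Publ. Math. \textbf{58} (1983), 83--196.

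\bibitem[Gro86]{Gromov86}
M.~Gromov, \emph{Large Riemannian manifolds}, Curvature and topology of Riemannian manifolds (Katata, 1985), Lecture Notes in Math., vol. 1201, Springer, 1986, pp.~108--121.

\bibitem[Gut10a]{GuthMet}
L.~Guth, \emph{Metaphors in systolic geometry}, Proceedings of the International Congress of Mathematicians, vol.~II, 2010, pp.~745--768.

\bibitem[Gut10b]{Guth10}
L.~Guth, \emph{Systolic inequalities and minimal hypersurfaces}, Geom. Funct. Anal. \textbf{19} (2010), 1688--1692.

\bibitem[Gut11]{Guth11}
L.~Guth, \emph{Volumes of balls in large Riemannian manifolds}, Ann. of Math. (2) \textbf{173} (2011), 51--76.

\bibitem[KN13]{KN13}
D.~Kotschick and C.~Neofytidis, \emph{On three-manifolds dominated by circle bundles}, Math. Z. \textbf{274} (2013), 21--32; arXiv:1202.6302.

\bibitem[MS86]{MS86}
V.~D. Milman and G.~Schechtman, \emph{Asymptotic theory of finite-dimensional normed spaces}, with an appendix by M.~Gromov, Lecture Notes in Math., vol. 1200, Springer, 1986.

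\bibitem[Nab22]{Nabutovsky22}
A.~Nabutovsky, \emph{Linear bounds for constants in Gromov's systolic inequality and related results}, Geom. Topol. \textbf{26} (2022), 3123--3142.

\bibitem[Pap20]{Papasoglu20}
P.~Papasoglu, \emph{Uryson width and volume}, Geom. Funct. Anal. \textbf{30} (2020), 574--587.

\bibitem[Sio58]{Sion58}
M.~Sion, \emph{On general minimax theorems}, Pacific J. Math. \textbf{8} (1958), 171--176.

\bibitem[SY79]{SY79}
R.~Schoen and S.-T. Yau, \emph{On the structure of manifolds with positive scalar curvature}, Manuscripta Math. \textbf{28} (1979), 159--183.

\bibitem[Vil09]{Villani09}
C.~Villani, \emph{Optimal transport: old and new}, Grundlehren der mathematischen Wissenschaften, vol. 338, Springer, 2009.

\end{thebibliography}

\end{document}
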